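\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\bis}{bis}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\SoS}{SoS}
\DeclareMathOperator{\Poi}{Poi}

\title{A sharp threshold for the complexity of \textsc{Min-Bisection}\\ in the planted bisection model}
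\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The planted bisection model was designed to test whether \textsc{Min-Bisection} is easy on average. We show that the answer changes at a sharp threshold, which is different from the thresholds for recovering the planted communities. Suppose that a vertex has on average $a$ neighbors in its own community and $b\le a$ in the other, where $d=a+b$ is a large constant. The threshold is $(a-b)^2\sim d\log d$.

Above it, the degree-four sum-of-squares relaxation is exact, and a minimum bisection can be found and proved optimal in polynomial time. Below it, sum-of-squares needs degree linear in the number of vertices. We also give a reduction from random constraint satisfaction problems that reaches the same threshold. Under the hypothesis of Barak, Kindler and Steurer, no polynomial-time algorithm certifies the minimum bisection when $Cd\le(a-b)^2\le(1-\eps)d\log d$. Under a nondeterministic form of that hypothesis, short certificates do not exist anywhere below the threshold, including in Erd\H{o}s--R\'enyi graphs.
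\end{abstract}

\section{Introduction}

Split $2n$ vertices into two communities of size $n$, and join each pair independently, with probability $p$ inside a community and $q$ across. This is the planted bisection model. It entered computer science through the work of Bui, Chaudhuri, Leighton and Sipser~\cite{BCLS}, Boppana~\cite{Bop}, and Dyer and Frieze~\cite{DF}, who wanted to know when the NP-hard problem \textsc{Min-Bisection} can be solved quickly on a random input. Their algorithms do more than guess the optimum. Those of~\cite{BCLS,Bop} return a proof of optimality, and that of~\cite{DF} is always correct and runs in polynomial expected time.

Most later work approached this question by recovering the communities, which works when they form the minimum bisection. Mossel, Neeman and Sly~\cite{MNS} determined exactly when that happens: every vertex must agree with the majority of its neighbors. This settles the statistical problem, but it says nothing about the complexity of \textsc{Min-Bisection} once some vertices are in a minority. Coja-Oghlan~\cite{CO} showed that the problem stays easy well beyond that point, even for bounded average degree. As far as we know, it was open where it becomes hard, and no reduction from a standard assumption showed that it becomes hard at all.

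We locate the transition for graphs of large bounded average degree $d$. Exact recovery requires the fraction of vertices in a minority to be $o(1/n)$. Tractability requires it to be at most about $1/\sqrt d$. On one side of this threshold we give an algorithm. On the other we give an unconditional lower bound for the sum-of-squares hierarchy, and a reduction that applies to arbitrary certifying algorithms.

\section{Definitions and results}

A \emph{bisection} of a vertex set $V$ is a vector $\tau\in\{\pm1\}^V$ with $\sum_v\tau_v=0$. We write $\cut(\tau)$ for the number of edges whose ends have different signs, and $\bis(G)$ for the least value of $\cut(\tau)$ over bisections.

\begin{definition}[Planted bisection model]
Fix rational numbers $a\ge b\ge0$, and let $|V|=N=2n$. Choose a uniformly random bisection $\sigma$. Join $u$ and $v$ independently, with probability $p=a/n$ if $\sigma_u=\sigma_v$ and $q=b/n$ otherwise. Call the resulting graph $G$, and put
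\[
d=a+b,\qquad \mu=a-b,\qquad s=\frac{(a-b)^2}{a+b}.
\]
\end{definition}

An event holds a.a.s.\ if its probability tends to one as $n\to\infty$ with $a$ and $b$ fixed. Logarithms are natural.

\begin{definition}[Sum-of-squares]
A \emph{pseudo-expectation} of degree $D$ is a linear functional $\pE$ on polynomials of degree at most $D$ on $\{\pm1\}^V$ such that $\pE1=1$, $\pE f^2\ge0$ when $\deg f\le D/2$, and $\pE[f\sum_v\tau_v]=0$ when $\deg f<D$. The least possible value of $\pE\cut(\tau)$ is $\SoS_D(G)$.
\end{definition}

Always $\SoS_D(G)\le\bis(G)$. An algorithm is \emph{errorless} if on every graph it either returns a minimum bisection or reports failure.

\begin{theorem}[The threshold]\label{thm:main}
For every $\eps>0$ there is a $d_0$ such that the following hold whenever $d\ge d_0$.
\begin{enumerate}
\item[(a)] If $s\ge(1+\eps)\log d$, then a.a.s.\ $\SoS_4(G)=\bis(G)$. Moreover, there is an errorless polynomial-time algorithm that a.a.s.\ does not fail.
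\item[(b)] If $s\le(1-\eps)\log d$, then for some $c=c(a,b)>0$, a.a.s.\ $\SoS_{cn}(G)\le\bis(G)-n$.
\end{enumerate}
\end{theorem}

Our second theorem extends (b) beyond one family of relaxations.

\begin{definition}[Certification]
A \emph{certifier} is a polynomial-time algorithm $\calA$, possibly randomized, whose output always satisfies $\calA(G)\le\bis(G)$. It is \emph{accurate} if $\calA(G)\ge\bis(G)-n$ with probability at least $3/4$, for all large $n$. A \emph{proof system} is a polynomial-time algorithm with $\calA(G,w)\le\bis(G)$ for all graphs $G$ and all strings $w$ of polynomial length. It is accurate if $\max_w\calA(G,w)$ meets the same requirement.
\end{definition}

An errorless algorithm that rarely fails gives an accurate certifier. So does an exact algorithm with polynomial expected running time, by Markov's inequality.

\begin{definition}[Random constraint satisfaction]
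Let $\F$ be a finite field. An additive subgroup $\calC\subset\F^K$ is \emph{pairwise independent} if any two coordinates of a uniform element of $\calC$ are independent and uniform. There are $\nu$ variables $x_1,\dots,x_\nu\in\F$. A \emph{literal} is a pair $(i,t)\in[\nu]\times\F$, and its value is $x_i+t$. A \emph{constraint} is a $K$-tuple of literals, satisfied if their values form an element of $\calC$. A random instance of density $\Delta$ has $\lceil\Delta\nu\rceil$ independent uniform constraints.

A \emph{$\zeta$-refuter} is a randomized polynomial-time algorithm that, for infinitely many $\nu$, accepts a random instance with probability at least $2/3$, and accepts each $(1-\zeta)$-satisfiable instance with probability at most $1/3$. A \emph{nondeterministic} refuter may also read a witness, chosen in view of the instance and the coins.
\end{definition}

\begin{hypothesis}\label{hyp}
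There is no $\zeta$-refuter for any pairwise independent $\calC$, any constant density $\Delta$, and any constant $\zeta>0$.
\end{hypothesis}

Over $\F_2$ this is, for randomized algorithms, a special case of the random CSP hypothesis of Barak, Kindler and Steurer~\cite{BKS}, which generalizes that of Feige~\cite{Fei}. It is known to hold for sum-of-squares of linear degree~\cite{Gri,Sch,Tul,KMOW}. Its \emph{nondeterministic form} excludes nondeterministic refuters as well. This is a stronger assumption, but the best nondeterministic refutations that we know of~\cite{FKO} need polynomially large density.

\begin{theorem}[Hardness below the threshold]\label{thm:hard}
For every $\eps>0$ there are $d_0$ and $s_0$ such that the following hold whenever $d\ge d_0$ and $s\le(1-\eps)\log d$.
\begin{enumerate}
\item[(a)] If $s\ge s_0$, then Hypothesis~\ref{hyp} implies that there is no accurate certifier. The hypothesis is needed only for the Hadamard predicates, in which $\calC$ is the set of affine functions $\F_2^r\to\F_2$.
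\item[(b)] The nondeterministic form of Hypothesis~\ref{hyp} implies that there is no accurate proof system. This includes the Erd\H{o}s--R\'enyi case $a=b$.
\end{enumerate}
\end{theorem}

The threshold has a local explanation in terms of the following quantity.

\begin{definition}
The \emph{majority} of $v$ with respect to $\tau$ is $M_v(\tau)=\tau_v\sum_{u\sim v}\tau_u$. We write $M_v$ for $M_v(\sigma)$.
\end{definition}

When $s$ is of order $\log d$, a fraction $P=e^{-s/2+o(s)}$ of the vertices have $M_v\le0$. A typical vertex has majority $d^{1/2+o(1)}$, and about $Pd$ of its neighbors are in a minority. The threshold $s=\log d$ is the point at which these unreliable neighbors become numerous enough to outvote it.

\subsection{The algorithm}

We solve the standard semidefinite relaxation with triangle inequalities. The analysis has three steps. A spectral argument shows that every optimal solution agrees with $\sigma$ on a large core. Next, a vertex is forced as soon as more than half of its neighbors are forced to the same sign. Each round of forcing shrinks the undecided set by a factor of about $P\sqrt d$, until only small components remain. Finally, the triangle inequalities are exact on those components.

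\subsection{The reduction}

Below the threshold, a nearly optimal bisection has a set $S$ of vertices with small majorities, and a typical vertex has many more than $\sqrt d$ neighbors in $S$. We treat the vertices of $S$ as literals and the other vertices as constraints. A satisfying assignment describes a way to flip part of $S$ that leaves most majorities almost unchanged and overturns a few. Flipping the overturned vertices then gains more than was paid on $S$.

The difficulty is that $S$ depends on the graph, so the edges leaving $S$ are not uniformly random. We choose $S$ by a randomized rule that is insensitive to any single edge. We then resample the edges leaving $S$ from their exact conditional law, a bounded number at a time, by rejection sampling. The proposals are the constraints of the given instance. If the instance is random, the law of the graph is unchanged. If it is nearly satisfiable, the graph acquires a better bisection.

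\subsection{Relation to prior work}

The threshold at which $\sigma$ is the minimum bisection was found in~\cite{MNS}, and for logarithmic degrees by Abbe, Bandeira and Hall~\cite{ABH}. The basic semidefinite relaxation attains it in the logarithmic regime~\cite{HWX,Ban}. For bounded degrees, $\sigma$ is not optimal when $b>0$.

The closest result to ours is that of Coja-Oghlan~\cite{CO}, who finds and certifies a minimum bisection when $s\ge C\log d$ for a sufficiently large constant $C$. Under the same condition, Coja-Oghlan, Cooley, Kang and Skubch~\cite{CCKS} compute the limit of $\bis(G)/n$. We take from these papers the picture of a frozen core surrounded by small components, which goes back to Alon and Kahale~\cite{AK}. Our spectral step follows Boppana~\cite{Bop}. Near the threshold the complement of our core has average degree almost $\sqrt d$, which is why the rounds of forcing are needed.

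On the negative side, Feige~\cite{Fei} deduced from his hypothesis that \textsc{Min-Bisection} is hard to approximate, on graphs built for the purpose. For sparse random graphs, Bandeira, Banks, Kunisky, Moore and Wein~\cite{BBKMW} gave evidence that cuts are hard to certify, by analyzing restricted classes of algorithms. Sum-of-squares lower bounds were proved at degree four for \textsc{Max-Cut}~\cite{MRX} and at constant degree for independent sets~\cite{KPX}. These results concern graphs with no planted bisection.

\subsection{Other related work, and open problems}

Several of our tools are borrowed. Linear codes were used to hide dense subgraphs in~\cite{BCGVZ}, and the hardness of random Hadamard constraints is also assumed in~\cite{KM}. Our pseudo-expectation is the one of Grigoriev, Schoenebeck and Tulsiani~\cite{Gri,Sch,Tul}, and we enforce balance by local corrections in the spirit of~\cite{KOS}. Rejection sampling is a common device in average-case reductions~\cite{BBH}. Our insensitive rules are those of differential privacy, in particular the exponential mechanism~\cite{MT}. The count of bisections with no small majorities is a planted version of a calculation of Bray and Moore~\cite{BrM}; see~\cite{DGZ,MSS} for rigorous results without planting.

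Three questions remain open. We do not rule out a heuristic that usually finds a minimum bisection but cannot tell when it has done so. For $s<s_0$, our reduction needs the nondeterministic hypothesis. Finally, we treat only large constant $d$, and do not claim that the threshold is the same in dense graphs.

\section{Majorities and graph structure}

We condition on $\sigma$ throughout, and assume that $\eps\le1/5$ and that $d$ is large in terms of $\eps$. The letters $C$ and $c$ denote positive absolute constants, which need not be the same at each occurrence. Let $A$ be the adjacency matrix, and put
\[
\bar A=\frac dN\one\one^T+\frac\mu N\sigma\sigma^T .
\]
This matrix is positive semidefinite and equals $\E A$ off the diagonal. For $X\subset V$, let $\tau^X$ be $\tau$ with the signs in $X$ reversed, and let $\tau_X$ equal $\tau$ on $X$ and zero elsewhere. Counting the edges leaving $X$ gives
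\begin{equation}\label{eq:flip}
\cut(\tau^X)-\cut(\tau)=\sum_{v\in X}M_v(\tau)-\tau_X^TA\tau_X .
\end{equation}

\subsection{Typical graphs}

\begin{lemma}
A.a.s.\ $G$ has the following properties, in which case we call it \emph{typical}.
\begin{enumerate}
\item[(T1)] All degrees are at most $\log n$, and at most $N/d$ edges meet a vertex of degree above $2d$. If $A'$ is the adjacency matrix with these edges deleted, then $\|A'-\bar A\|\le C\sqrt d$.
\item[(T2)] If $d^{-2/3}\le\alpha\le1$ and $z\in\{0,\pm1\}^V$ has at most $\alpha N$ nonzero entries, then $|z^T(A-\bar A)z|\le C\alpha^{7/5}\sqrt d\,N$.
\item[(T3)] Every $\tau\in\{\pm1\}^V$ has $\tau^T(A-\bar A)\tau\le1.68\sqrt d\,N$.
\item[(T4)] For some $c_d>0$ depending only on $d$, any $j\le c_dN$ vertices span at most $1.05j$ edges. Any connected set of $j\le\log n+1$ vertices spans at most $j+\kappa-2$ edges, where $\kappa=\lceil2\log d\rceil$.
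\end{enumerate}
\end{lemma}

\begin{proof}
The degree bounds in (T1) are standard. Le, Levina and Vershynin~\cite[Theorem~1.1]{LLV} prove the following for independent edges with largest probability $D/N$. A.a.s., after deleting the edges at any set of at most $10N/D$ vertices, the adjacency matrix is within $C(\sqrt D+\sqrt{D'})$ of $\E A$ in norm, where $D'$ is the largest remaining degree. Here $D,D'\le2d$, which gives (T1).

For fixed $z$, the sum $\frac12z^T(A-\E A)z$ has independent terms bounded by one, and variance at most $\alpha^2dN$. By Bernstein's inequality, (T2) fails for $z$ with probability at most $2\exp(-cC\alpha^{4/5}N)$. There are $\exp(O(\alpha\log(2/\alpha)N))$ choices of $z$, so a union bound applies when $C$ is large. In (T3) the variance is at most $dN/2$, and the failure probability for each $\tau$ is at most $e^{-0.7N}=o(2^{-N})$.

The first part of (T4) is the usual first moment bound. The expected number of sets violating the second is at most $\sum_{j\le\log n+1}(eN)^jj^{2\kappa}(2d/N)^{j+\kappa-1}=o(1)$.
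\end{proof}

We use two more standard facts. For every fixed radius, a.a.s.\ all but $\sqrt n$ of the balls of that radius in $G$ are trees. Also, by Freedman's inequality, a function of $G$ that changes by $O(1)$ when one edge is changed is within $n^{2/3}$ of its mean with probability $1-O(e^{-n^{1/4}})$. We refer to this as \emph{concentration}.

\subsection{Soft pairs}\label{sec:soft}

In this subsection $s\le(1-\eps)\log d$. Fix $\eta=10^{-4}$ and a sufficiently small absolute constant $c_0$. Call $\rho$ \emph{admissible} if
\[
d^{-1/2+\eps/5}\le\rho\le c_0(1+s)^{-2}\qquad\text{and}\qquad \rho d/2-\eta\sqrt d\ \text{ is a power of two}.
\]
Within this range, consecutive admissible values differ by a factor of at most two. Our parameters are an admissible $\rho$, a number $\beta\in[1.7,\sqrt s+2]$, and an alphabet size $Q\in\{2,1024\}$. Put
\[
\nu=\lfloor\rho n/Q\rfloor,\qquad \lambda_2=0.1,\qquad\lambda_{1024}=0.87,\qquad \Xi=\frac{\rho\sqrt d\,N}{Q\beta}.
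\]
All our gains will be of order $\Xi$. Note that $\Xi\ge d^{\eps/6}N$.

\begin{definition}
A \emph{pair} $(\tau,S)$ consists of a bisection $\tau$ and a set $S=S_+\cup S_-$ with exactly $\nu Q$ vertices on each side of $\tau$. It is \emph{soft} if
\[
\sum_{v\in V}M_v(\tau)\le\beta\sqrt d\,N\qquad\text{and}\qquad\sum_{v\in S}M_v(\tau)\le\frac{\lambda_Q}\beta\sqrt d\,|S| .
\]
\end{definition}

For a bisection $\tau$, let $h(\tau)=\sqrt s\,|\langle\sigma,\tau\rangle|/N$. By (T3),
\begin{equation}\label{eq:mean}
\sum_vM_v(\tau)=\tau^TA\tau\le(h(\tau)+1.68)\sqrt d\,N .
\end{equation}
The next two propositions are proved in Section~\ref{sec:estimates}.

\begin{proposition}\label{prop:soft}
Let $\rho\le d^{-1/2+\eps/4}$ be admissible. A.a.s., every bisection $\tau$ belongs to a pair with
\[
\sum_{v\in S}M_v(\tau)\le\frac{0.86}{h(\tau)+1.7}\sqrt d\,|S| .
\]
\end{proposition}

\begin{definition}
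A \emph{rule} draws a label $\omega$ from a law $\pi(\,\cdot\mid G)$. The label determines a pair $(\tau,S)$, or declares failure, without further reference to $G$. Both steps may use $\sigma$. The rule is
\begin{itemize}
\item \emph{stable} if changing one edge changes each $\pi(\omega\mid G)$ by a factor bounded independently of $n$;
\item \emph{efficient} if one can sample $\omega$, compute $\pi(\omega\mid G)$ and find the pair in polynomial time;
\item \emph{good} if a.a.s.\ the pair is soft and $\cut(\tau)\le\bis(G)+\Xi/400$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:rules}
\begin{enumerate}
\item[(a)] If $s\ge s_0(\eps)$, there is a stable, efficient, good rule with $Q=2$, for some $\rho$ and $\beta$.
\item[(b)] Every infinite sequence of values of $n$ has a subsequence along which there is a stable good rule with $Q=1024$, for some $\rho$ and $\beta$.
\end{enumerate}
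\end{proposition}

\section{Sufficient condition for tractability}

Here $s\ge(1+\eps)\log d$. Put $\gamma=\eps/12$, $\alpha=d^{-1/2-3\gamma}$ and $\theta=C_1\sqrt d$, where $C_1$ is a large absolute constant.

\subsection{The forcing step}

\begin{definition}
For $k\ge0$, the \emph{core} $H_k(G)$ is the largest set $H$ in which every vertex $v$ has $\deg v\le2d-k$ and has at least $\frac12\deg v+\theta+k$ neighbors in $H$ from its own community. Color $H_k(G)$ according to $\sigma$. Then, as long as possible, give an uncolored vertex $v$ a color that is shared by more than $\frac12\deg v+k$ of its neighbors. Call the resulting partial coloring $\chi_k(G)$, and let $U_k$ be the uncolored set.
\end{definition}

The core exists because its defining property is closed under unions. The order of coloring is irrelevant, because a vertex cannot have more than half of its neighbors in each of two colors. We are interested in $k=0$, and the slack $k$ serves only to remove dependencies. Call $B\subset V$ \emph{spread} if every vertex outside $B$ has at most $\kappa$ neighbors in $B$.

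\begin{lemma}\label{lem:compare}
If $B$ is spread, then $\chi_{k+\kappa}(G-B)$ extends the restriction of $\chi_{k+2\kappa}(G)$ to $V\setminus B$, and $\chi_k(G)$ extends $\chi_{k+\kappa}(G-B)$.
\end{lemma}

\begin{proof}
Deleting or restoring $B$ changes at most $\kappa$ edges at any other vertex. Hence $H_{k+2\kappa}(G)\setminus B\subset H_{k+\kappa}(G-B)\subset H_k(G)$. Now use induction along the process with the larger slack. Whenever it colors a vertex $v\notin B$, the other process eventually has enough neighbors of $v$ in that color, so it also colors $v$. The colors agree, since every colored vertex agrees with more than half of its neighbors.
\end{proof}

\begin{lemma}\label{lem:one}
Fix $B$ with $|B|\le\log n$, a vertex $v\in B$, and a function $\chi:V\setminus B\to\{0,\pm1\}$ that differs from $\sigma$ in at most $\alpha N$ places. Let $\Lambda=\sigma_v\sum_{u\sim v,\,u\notin B}\chi_u$. Then $\Pr(\Lambda\le6\theta)\le\alpha/10$. If also $\chi$ has at most $wN/d$ zeros, where $d^\gamma\le w\le\alpha d$, then
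\[
\Pr\big(|\Lambda|\le6w\text{, or $v$ is adjacent to more than $4w$ zeros}\big)\le wd^{-1-3\gamma}.
\]
\end{lemma}

\begin{proof}
We have $\E\Lambda\ge\mu-4\alpha d-o(1)\ge\mu-\sqrt d$. With $t=\sqrt{(\log d)/d}$,
\[
\log\E e^{-t\Lambda}\le-t\,\E\Lambda+(\tfrac12+t)t^2d\le-\big(\sqrt{1+\eps}-\tfrac12\big)\log d+\sqrt{\log d}+1\le-(\tfrac12+4\gamma)\log d .
\]
Since $e^{6t\theta}=d^{o(1)}$, the first claim follows. Under the law tilted by $e^{-t\Lambda}$, the variable $\Lambda$ is a signed sum of independent Bernoulli variables with variance at least $d/2$. Its atoms therefore have mass at most $C/\sqrt d$. Undoing the tilt gives $\Pr(\Lambda=j)\le d^{-1-4\gamma+o(1)}$ for $|j|\le\sqrt d$, and we sum this over $|j|\le6w$. The number of adjacent zeros has mean at most $2w$, so it exceeds $4w$ with probability at most $e^{-2w/3}$.
\end{proof}

\begin{proposition}\label{prop:shatter}
A.a.s.\ $|V\setminus H_0|\le\alpha N$, and every component of $G[U_0]$ has fewer than $\log n$ vertices and at most one cycle.
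\end{proposition}

\begin{proof}
Let $r=\lceil1/\gamma\rceil$, $k_i=2\kappa(r+1-i)$ and $w_i=\max\{\alpha d^{1-i\gamma},d^\gamma\}$. Then $2k_0\le d^\gamma$, $k_{r+1}=0$ and $w_r=d^\gamma$. Let $\calE_i$ be the event that $|V\setminus H_{k_0}|\le\alpha N$ and $|U_{k_i}|\le w_iN/d$.

We first show that $\calE_0$ holds a.a.s. Discard the vertices with $M_v\le6\theta$ or $\deg v>2d-k_0$. By Lemma~\ref{lem:one} and concentration, there are at most $\alpha N/3$ of them. Then discard, one at a time, vertices that violate the condition defining $H_{k_0}$. Each of these has at least $\theta$ previously discarded neighbors. If we ever discarded $\lfloor\alpha N\rfloor$ vertices, they would span at least $\theta\alpha N/2$ edges. But (T2) allows only $\alpha^2dN+C\alpha^{7/5}\sqrt d\,N$, which is smaller.

Now fix $B$ with $|B|\le\log n$ and let $\chi=\chi_{k_i-\kappa}(G-B)$, with zeros at uncolored vertices. Suppose that $\calE_i$ holds and $B$ is spread. By Lemma~\ref{lem:compare}, $\chi$ satisfies the assumptions of Lemma~\ref{lem:one} with $w=w_i$, and $\chi_{k_{i+1}}(G)$ extends $\chi$. Call $v\in B$ \emph{light} if it has at most $d^\gamma$ neighbors in $B$. If a light vertex lies in $U_{k_{i+1}}$ and is adjacent to at most $4w_i$ zeros, then $|\Lambda|\le4w_i+d^\gamma+2k_{i+1}\le6w_i$. Given $G-B$ and $G[B]$, the edges from different vertices of $B$ to $V\setminus B$ are independent. Therefore
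\begin{equation}\label{eq:product}
\Pr\big(B\subset U_{k_{i+1}},\ B\text{ spread},\ \calE_i\ \big|\ G[B]\big)\le(w_id^{-1-3\gamma})^{\#\{\text{light vertices}\}} .
\end{equation}

A given set of fixed size $j$ is a.a.s.\ spread and spans no edges. So~\eqref{eq:product} gives
\[
\E\big[(|U_{k_{i+1}}|/N)^j;\calE_i\big]\le(w_id^{-1-3\gamma})^j+o(1),
\]
and $\Pr(\calE_i\setminus\calE_{i+1})\le d^{-2\gamma j}+o(1)$ by Markov's inequality. As $j$ is arbitrary, $\calE_r$ holds a.a.s.

Finally, use~\eqref{eq:product} with $i=r$ for connected sets of size $j\le\log n$. Under (T4), such a set is spread and at most $4jd^{-\gamma}$ of its vertices are not light. The right side of~\eqref{eq:product} is then at most $d^{-(1+\gamma)j}$. There are at most $(eN)^j$ trees on $j$ vertices of $V$, and each is present with probability at most $(2d/N)^{j-1}$. On $\calE_r$ and (T4), the expected number of such trees in $G[U_0]$ is thus at most $N(2ed^{-\gamma})^j$. This is $o(1)$ for $j=\lfloor\log n\rfloor$. Likewise, the expected number of trees with two extra edges and at most $\log n$ vertices is at most $\frac{2d}N\sum_jj^4(2ed^{-\gamma})^j=o(1)$.
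\end{proof}

\subsection{The relaxation}

From now on $G$ is typical and satisfies the conclusion of Proposition~\ref{prop:shatter}. Write $H$, $\chi$, $U$ for $H_0$, $\chi_0$, $U_0$, and let $W=V\setminus H$. Let $\opt$ be the least value of $\cut(\tau)$ over all $\tau\in\{\pm1\}^V$ extending $\chi$, balanced or not.

Let $\calY$ be the set of positive semidefinite matrices with unit diagonal that satisfy the triangle inequalities
\[
1+\iota_1\iota_2Y_{uv}+\iota_1\iota_3Y_{uw}+\iota_2\iota_3Y_{vw}\ge0\qquad(u,v,w\in V,\ \iota\in\{\pm1\}^3).
\]
For $Y\in\calY$, put $\cut(Y)=\sum_{uv\in E(G)}(1-Y_{uv})/2$. For colored $v$, put
\[
e_v=\frac1{|H|}\sum_{r\in H}\frac{1-\sigma_r\chi_vY_{rv}}2\ge0 .
\]

\begin{proposition}\label{prop:sdp}
Let $Y\in\calY$. Suppose that $Y\one=0$, or that $Y=\tau\tau^T$ where $\tau$ differs from $\sigma$ in at most $\alpha N$ places. Then
\[
\cut(Y)\ge\opt+\sum_{v\notin U}e_v .
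\]
\end{proposition}

\begin{proof}
Choose unit vectors with $\langle y_u,y_v\rangle=\sigma_u\sigma_vY_{uv}$, and let $D_{uv}=|y_u-y_v|^2/4$. Then $D$ is a pseudometric, and $\cut(Y)=\cut(\sigma)+\sum_{uv\in E(G)}\sigma_u\sigma_vD_{uv}$. Let $\bar y$ be the average of the $y_r$ over $r\in H$, and put
\[
z_v=y_v-\bar y,\qquad Z=\sum_{v\in H}|z_v|^2,\qquad \delta_v=\frac1{|H|}\sum_{r\in H}D_{rv}=\frac14\Big(|z_v|^2+\frac Z{|H|}\Big).
\]
For $v\in H$ we have $\delta_v=e_v$, and these sum to $Z/2$. Averaging the triangle inequality over $r$ gives
\begin{equation}\label{eq:tri}
|D_{vw}-\delta_w|\le\delta_v\qquad(v,w\in V).
\end{equation}

\emph{The core.} For $r\in H$, replace every $y_v$ with $v\in H$ by $y_r$. Let $Y'\in\calY$ be the average over $r$ of the resulting matrices. Its distances vanish inside $H$, equal $\delta_w$ between $H$ and $w\in W$, and are unchanged inside $W$. Let $M_v^H$ be the majority of $v$ in $G[H]$, and let $d_v^W$ count its neighbors in $W$. By~\eqref{eq:tri},
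\[
4\big(\cut(Y)-\cut(Y')\big)\ge\sum_{v\in H}M^H_v|z_v|^2-\sum_{u,v\in H}A_{uv}\sigma_u\sigma_v\langle z_u,z_v\rangle-\sum_{v\in H}d^W_v\Big(|z_v|^2+\frac Z{|H|}\Big).
\]
The definition of the core gives $M_v^H-d_v^W\ge2\theta$. By (T1), $\sum_{v\in H}d_v^W\le2d\alpha N+N/d\le\sqrt d\,|H|$. Since $\sum_{v\in H}z_v=0$, (T1) also bounds the middle sum by $C\sqrt d\,Z+\frac dN|\xi|^2$, where $\xi=\sum_{v\in H}\sigma_vz_v$.

We claim that $|\xi|^2\le4\alpha NZ$. If $Y\one=0$, then $\xi=-\sum_{w\in W}\sigma_wz_w$. By~\eqref{eq:tri}, $|\langle z_v,y_w\rangle|\le2\delta_v$ for all $w\in V$, and so $|\langle z_v,z_w\rangle|\le4\delta_v$. Taking the inner product of the two expressions for $\xi$ gives $|\xi|^2\le2|W|Z$. If instead $Y=\tau\tau^T$, take $y_v=\sigma_v\tau_v$, and let $f$ be the fraction of $H$ on which $y_v=-1$. Then $\sum_{v\in H}|z_v|=Z=4f(1-f)|H|\le4\alpha N$, and the claim follows again. Altogether,
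\[
\cut(Y)-\cut(Y')\ge\tfrac14\big(2\theta-(C+2)\sqrt d\big)Z\ge Z/2=\sum_{v\in H}e_v .
\]

\emph{The forced vertices.} Write $Y'$ as the Gram matrix of unit vectors $x_v$. There is a unit vector $x_*$ with $x_v=\sigma_vx_*$ on $H$, and $e_v=(1-\chi_v\langle x_*,x_v\rangle)/2$ for colored $v\notin H$. Replace these $x_v$ by $\chi_vx_*$, in the order in which they were colored. The triangle inequalities are preserved. When $v$ is replaced, each edge to an earlier vertex of the same color drops from $e_v$ to $0$, and every other edge at $v$ changes by at most $e_v$. More than half of the edges at $v$ are of the first kind, so the cut drops by at least $e_v$.

\emph{The remaining components.} Add to a component of $G[U]$ a vertex $*$ adjacent to all its vertices. The result is planar, since the component has at most one cycle. By a theorem of Barahona and Mahjoub~\cite{BM}, the restriction of a solution of the triangle inequalities to the edges of a graph with no $K_5$ minor is a convex combination of cuts. So each component has a random sign vector $\tau$ with $\E\tau_v=\langle x_*,x_v\rangle$ at its vertices and $\E\tau_u\tau_v=\langle x_u,x_v\rangle$ on its edges. The value that remains is therefore an average of cuts extending $\chi$, and is at least $\opt$.
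\end{proof}

\subsection{Balancing and rounding}

\begin{lemma}\label{lem:balance}
A.a.s.\ some bisection extends $\chi$ and has cut equal to $\opt$.
\end{lemma}

\begin{proof}
Let $F(j)$ be the least cut among sign vectors with sum $j$ that differ from $\sigma$ in at most $\alpha N$ places. Exchanging the communities shows that $F(j)$ and $F(-j)$ have the same law. By concentration, a.a.s.\ $|F(j)-F(-j)|\le2n^{2/3}$ for all feasible $j$.

Suppose that an optimal extension of $\chi$ has sum $j$. Then some $\tau$ within distance $\alpha N$ of $\sigma$ has sum $-j$ and cut at most $\opt+2n^{2/3}$. For $Y=\tau\tau^T$, each colored vertex with $\tau_v\ne\chi_v$ has $e_v\ge1/2$. By Proposition~\ref{prop:sdp} there are $O(n^{2/3})$ such vertices. Correcting them changes the cut by $O(n^{2/3}\log n)$, so afterwards only $O(n^{2/3}\log n)$ components of $G[U]$ are not optimal. Correcting those as well, we obtain an optimal extension with sum $-j+o(n)$.

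It follows that the largest and smallest sums of optimal extensions add up to $o(n)$. This remains true if isolated vertices are left out of the sums. Passing from one extreme to the other a component at a time, we find an optimal extension whose sum over non-isolated vertices is $o(n)$. A.a.s.\ there are $(e^{-d}+o(1))N$ isolated vertices, and we choose their signs to make the total zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Let $L^*$ be the minimum of $\cut(Y)$ over $Y\in\calY$ with $Y\one=0$. The second moments of a degree-four pseudo-expectation are feasible for this program, because each triangle inequality is a multiple of the square of a quadratic on the cube. By Proposition~\ref{prop:sdp} and Lemma~\ref{lem:balance}, a.a.s.
\[
\opt\le L^*\le\SoS_4(G)\le\bis(G)\le\opt .
\]

The algorithm computes $L^*$ to accuracy $10^{-3}$. For all $r,v\in V$ and $\iota=\pm1$, it also minimizes $\cut(Y)+(1-\iota Y_{rv})/100$ to the same accuracy. It calls $\iota$ \emph{allowed} for $(r,v)$ if the two computed values differ by less than $1/200$. For each $r$, it fixes the sign of every $v$ with exactly one allowed sign. If the other vertices form components of size at most $\log n$, it finds the best balanced completion, by enumeration within components and dynamic programming over the sum. It returns a bisection only if the cut is within $1/2$ of the computed value of $L^*$, so it is errorless.

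To see that it succeeds, take $r\in H$ and a minimum bisection $\tau$. The sign $\tau_r\tau_v$ is allowed for every $v$. Let $v$ be colored. If $\cut(Y)\le\opt+1/10$, then $e_v,e_r\le1/10$, and~\eqref{eq:tri} gives $\sigma_r\chi_vY_{rv}\ge1-2e_v-2e_r>0$. Hence $-\sigma_r\chi_v$ is not allowed. So all unfixed vertices lie in $U$, and $\tau_r\tau$ is one of the completions considered.
\end{proof}

\section{Necessary condition for tractability}

Here $s\le(1-\eps)\log d$, and $\rho,\beta,Q$ are as in Section~\ref{sec:soft}. Choose a power of two $R$ such that
\[
\Gamma:=R(Q-1)\in\big[\tfrac34\beta\sqrt d,\ \tfrac32\beta\sqrt d\,\big],
\]
and define $\ell$, $L$ and $g$ by
\[
\ell=RQ^2,\qquad L\ell=\rho d/2-\eta\sqrt d,\qquad g=\frac\ell{2L}.
\]
These are powers of two. The lower bound on $\rho$ gives $L\ge1$. Also $2L\le R$, because $2L\ell\le\rho d\le\Gamma^2\le R\ell$.

\subsection{The code}

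Let $\F$ and $\K$ be the fields with $Q$ and $R$ elements, and fix a surjective additive map $\varpi:\K\to\F$. A \emph{position} is a tuple $(w,i,j,z)\in\F^2\times\K\times\K\times\F^2$. Let $\calC$ consist of the functions
\[
(w,i,j,z)\mapsto t_0+\langle t_1,w\rangle+\varpi(t_2i+t_3j)+\langle t_4,z\rangle ,
\]
where $t_0\in\F$, $t_1,t_4\in\F^2$ and $t_2,t_3\in\K$. For a uniform codeword, the difference of the values at two distinct positions is uniform and independent of $t_0$. So $\calC$ is pairwise independent. When $Q=2$, it is the set of all affine functions on a vector space over $\F_2$.

The $\ell$ positions with given $(w,i)$ form a \emph{row}. Call half of the elements $i\in\K$, and their rows, \emph{positive}, and call the others \emph{negative}. For positive $i$ let $f_i(z)=z_1z_2$. For negative $i$, identify $\F^2$ with the field of order $Q^2$ and let $f_i(z)=z^{Q+1}$ be the norm. Put
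\[
\psi(w,i,j,z)=w_1w_2+\varpi(ij)+f_i(z).
\]
Divide the rows into $g$ \emph{seats}, each made of $L$ positive and $L$ negative rows with a common $w$. Given a word $y$ and a value $c\in\F$, the \emph{score} of a seat is the number of occurrences of $c$ in its positive rows minus the number in its negative rows.

\begin{lemma}\label{lem:code}
For every $y\in\calC+\psi$ and every $c\in\F$, at least $Q-1$ seats have score $\Gamma$. If $y$ is uniform in $\calC+\psi$, each seat has score $\Gamma$ with probability $Q/g$.
\end{lemma}

\begin{proof}
In row $(w,i)$, the dependence on $j$ is through $\varpi((i+t_3)j)$. If $i\ne t_3$, every value therefore occurs exactly $RQ$ times. Let $i=t_3$. Both quadratic forms $f_i$ have nondegenerate polar forms, so we can complete the square. The entries of the row are $k(w)+f_i(z+z_0)$ for some $z_0$, where $k(w)$ is $w_1w_2$ plus an affine function of $w$.

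The form $z_1z_2$ vanishes $2Q-1$ times and takes every other value $Q-1$ times. The norm vanishes once and takes every other value $Q+1$ times. Hence the seat containing row $(w,t_3)$ has score $R(Q-1)=\Gamma$ if $k(w)=c$, and $-R$ otherwise. Seats containing no such row have score zero.

The function $k$ takes every value at least $Q-1$ times, which proves the first claim. For the second, a given seat contains a row with $i=t_3$ with probability $2L/R$, and $k(w)$ is uniform given $t_3$. Finally, $2L/(RQ)=Q/g$.
\end{proof}

\subsection{Frames}

\begin{definition}
A \emph{frame} is a soft pair $(\tau,S)$ together with a set $T\subset V\setminus S$, divided into \emph{groups} of $g$ vertices, such that:
\begin{enumerate}
\item[(F1)] $|T|\ge(1-\eta)N$, half of $T$ is on each side of $\tau$, and $\sum_{u\in T}M_u(\tau)\le(\beta+\eta)\sqrt d\,|T|$;
\item[(F2)] $\tau_u$ and $M_u(\tau)$ are constant on each group, and $|M_u(\tau)|\le2d$ on $T$;
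\item[(F3)] each $u\in T$ has between $L\ell$ and $L\ell+2\eta\sqrt d$ neighbors in each of $S_+$ and $S_-$.
\end{enumerate}
The vertices of each group occupy the $g$ seats in a fixed order. A \emph{wiring} assigns distinct neighbors of $u$ in $S$ to the positions of the seat of $u$, for every $u\in T$. Positive rows receive neighbors on the same side of $\tau$ as $u$, and negative rows receive neighbors on the other side.
\end{definition}

\begin{lemma}\label{lem:frame}
In a typical graph, every soft pair extends to a frame. The set $T$ and its groups can be computed from the pair and the following data for each $u\notin S$: its majority $M_u(\tau)$, and its numbers of neighbors in $S_+$ and $S_-$.
\end{lemma}

\begin{proof}
The entries of $\bar A\one_{S_\pm}$ are within $\rho\mu+o(1)\le\eta\sqrt d/2$ of $\rho d/2=L\ell+\eta\sqrt d$. By (T1), $|(A'-\bar A)\one_{S_\pm}|^2\le Cd\rho N$. So all but $C\rho N$ vertices lie outside $S$, satisfy (F3) and have $|M_u(\tau)|\le2d$. Sort them by $(\tau_u,M_u(\tau))$ and form groups, discarding $O_d(1)$ leftover vertices. Then discard groups from the larger side until the sides are equal. We still have $|V\setminus T|\le C\rho N$. By (T1) and the Cauchy--Schwarz inequality,
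\[
\Big|\sum_{v\notin T}M_v(\tau)\Big|\le C\sqrt{\rho d}\,N+C\rho\mu N+2N/d .
\]
Together with softness and $\rho\le c_0(1+s)^{-2}$, this gives (F1).
\end{proof}

Suppose that the vertices of $S$ carry values $y_v\in\F$, and fix $c\in\F$. Through a wiring, each $u\in T$ then has a score. Let $X_S=\{v\in S:y_v=c\}$, and let $X_T\subset T$ be any set of vertices with score $\Gamma$. A vertex $u\in X_T$ has at most $2\eta\sqrt d$ unwired neighbors in the opposite half of $S$. Hence $\sum_{v\in X_S,\,v\sim u}\tau_u\tau_v\ge\Gamma-2\eta\sqrt d$. Writing
\[
b_u=2\Gamma-4\eta\sqrt d-M_u(\tau),
\]
we obtain from~\eqref{eq:flip} that
\begin{equation}\label{eq:move}
\cut(\tau^{X_S\cup X_T})-\cut(\tau)\le\sum_{v\in X_S}M_v(\tau)-\sum_{u\in X_T}b_u-\tau_{X_S}^TA\tau_{X_S}-\tau_{X_T}^TA\tau_{X_T}.
\end{equation}

\begin{lemma}\label{lem:gain}
We have $Q/g\le\rho$, and every frame satisfies $\sum_{u\in T}b_u>0$ and
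\[
\frac1Q\sum_{v\in S}M_v(\tau)-\frac{Q-1}g\sum_{u\in T}b_u\le-\frac\Xi{100}.
\]
In a typical graph, $-\tau_X^TA\tau_X\le\Xi/1000$ whenever $|X|\le\rho N$.
\end{lemma}

\begin{proof}
Since $\ell\ge Q\Gamma$ and $\Gamma^2\ge d$, we have $Q/g=2L\ell Q/\ell^2\le\rho$. The first term in the display is at most $\lambda_Q\Xi$. For the second, note that
\[
\frac{Q-1}g=\frac{2L\ell\,(1-1/Q)^3}{Q\Gamma^2},\qquad 2L\ell\ge(1-\eta)\rho d,\qquad\sum_{u\in T}b_u\ge(1-\eta)N\big(2\Gamma-(\beta+5\eta)\sqrt d\big)>0.
\]
Write $\Gamma=x\beta\sqrt d$. On $[3/4,3/2]$ we have $(2x-1)/x^2\ge8/9$. It follows that
\[
\frac{Q-1}g\sum_{u\in T}b_u\ge\Big(\frac89(1-1/Q)^3-8\eta\Big)\Xi .
\]
For both values of $Q$, $\frac89(1-1/Q)^3\ge\lambda_Q+0.011$, which proves the display. Finally, (T2) and $\bar A\succeq0$ give $-\tau_X^TA\tau_X\le C\rho^{7/5}\sqrt d\,N=CQ\beta\rho^{2/5}\Xi$. This is at most $\Xi/1000$ when $c_0$ is small.
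\end{proof}

\subsection{The sum-of-squares lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $\tau$ be a minimum bisection. Take $Q=1024$, $\beta=h(\tau)+1.7$ and an admissible $\rho\le d^{-1/2+\eps/4}$. By~\eqref{eq:mean}, Proposition~\ref{prop:soft} and Lemma~\ref{lem:frame}, a.a.s.\ $\tau$ belongs to a frame. Fix a wiring. On the unknowns $y\in\F^S$ impose one constraint for each $u\in T$: the values at its wired neighbors must be the restriction of a word of $\calC+\psi$ to its seat.

\emph{A functional on $\F^S$.} The characters of the additive group $\F^S$ take values $\pm1$. The \emph{weight} of a character is the number of unknowns on which it depends. A nontrivial character \emph{belongs to $u$} if it depends only on the wired neighbors of $u$ and is constant on the solutions of the constraint at $u$. By pairwise independence, its weight is at least three. A \emph{derivation} of length $j$ is a product of characters belonging to $j$ distinct vertices.

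Let $J=c_dN/(3L\ell)$, and consider a derivation of length $j\le J$. Suppose that its factors have total weight $m\ge3j$ and involve $m'$ unknowns. By (T4), $m\le1.05(j+m')$. At least $2m'-m\ge j/2$ unknowns therefore occur in exactly one factor, so the product has weight at least $j/2$.

Two derivations multiply to give a derivation. Hence a character has at most one derivation of length at most $J/2$. If it has one, let its pseudo-expectation be the product of the corresponding constants. Otherwise let it be zero. Call two characters of weight at most $J/16$ equivalent if their product has such a derivation. That derivation has length at most $J/4$, so the relation is transitive. The moment matrix of these characters is block diagonal, and each block has the form $xx^T$ for a sign vector $x$. It is thus positive semidefinite. In particular, on any bounded set of unknowns $\pE$ is a true expectation.

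\emph{Local laws.} Let $X_S=\{v\in S:y_v=0\}$, and let $X_T$ be the set of all $u\in T$ with score $\Gamma$ for $c=0$. Membership of $u\in T$ depends on its wired neighbors, and membership of $v\in S$ depends on $y_v$. Call these unknowns the \emph{scope} of the vertex.

Consider an edge $uu'$ inside $T$ or inside $S$ whose neighborhood of radius $20L\ell$ is a tree. A derivation of a character supported on the two scopes has length at most $8L\ell$. Each of its connected pieces has a nontrivial product and so meets the scopes. The derivation therefore lies within the tree. Suppose that it uses a constraint other than those at $u$ and $u'$, and take one that is farthest from the edge. Its factor depends on one of its children in the tree. That child lies in no other factor and in neither scope, which is a contradiction.

It follows that the two scopes are independent, and each is uniform among its locally valid assignments. The same argument applies to two vertices whose neighborhoods of radius $20L\ell$ are disjoint trees. By Lemma~\ref{lem:code}, such vertices lie in $X_S\cup X_T$ with probability $1/Q$ in $S$ and $Q/g$ in $T$. The exceptional vertices meet only $o(n)$ edges.

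Inequality~\eqref{eq:move} is a sum of inequalities that each involve boundedly many unknowns, so we may apply $\pE$ to it. With $\tau'=\tau^{X_S\cup X_T}$,
\[
\pE\cut(\tau')-\cut(\tau)\le\frac1Q\sum_{v\in S}M_v(\tau)-\frac Qg\sum_{u\in T}b_u-\frac{\tau_S^TA\tau_S}{Q^2}-\frac{Q^2}{g^2}\tau_T^TA\tau_T+o(n)\le-\frac\Xi{200}.
\]
Here we used Lemma~\ref{lem:gain}, and (T2) to bound the fourth term by $C\rho^2\sqrt d\,N\le\Xi/1000$. Since $S$ and $T$ are balanced, we also have $\pE(\sum_v\tau'_v)^2=o(N^2)$.

\emph{Exact balance.} Fix an even integer $B\ge4d^2$. Partition $V$ at random into blocks of size $B$ and at most one smaller block, which has even size. Averaged over the partition, the pseudo-expected square of the sum of $\tau'$ on a block is at most $B+o(1)$. So for some partition, the absolute values of the block sums have total pseudo-expectation at most $(1+o(1))N/\sqrt B$. Obtain $\tau''$ by flipping, according to a fixed rule, as few signs as possible in each block to make its sum zero. By (T1), this raises the pseudo-expected cut by at most $N$.

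The vector $\tau''$ is a bisection for every $y$, and each of its coordinates depends on at most $2L\ell B$ unknowns. Hence $f\mapsto\pE f(\tau'')$ is a pseudo-expectation of degree $cn$, for some $c=c(a,b)>0$. Its value is at most $\bis(G)-\Xi/200+N\le\bis(G)-n$.
\end{proof}

\subsection{The rewiring step}

Fix a frame and a wiring. Identify each of $S_+$ and $S_-$ with the set $[\nu]\times\F$ of literals, in a fixed order. To \emph{install} a constraint in a group, first delete the wired edges of that group. Then, if the constraint has literal $(i,t)$ at a position $x$ in the seat of $u$, join $u$ to the vertex $(i,t+\psi(x))$ in the half of $S$ prescribed by the sign of the row. These new edges become the wiring of the group. The installation is \emph{legal} if it creates no multiple edges. A \emph{rewiring} of $G$ by an instance is a graph obtained by legally installing distinct constraints of the instance in all the groups.

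Installation preserves the edges inside $S$, the edges inside $V\setminus S$, and the data in Lemma~\ref{lem:frame}. It therefore preserves $\cut(\tau)$, the sum $\sum_{v\in S}M_v(\tau)$, and the frame.

\begin{proposition}\label{prop:sound}
Let $G$ be typical, and suppose that some assignment violates at most $N/d^2$ constraints of the instance. Then every rewiring $G'$ has $\bis(G')\le\cut(\tau)-\Xi/200$.
\end{proposition}

\begin{proof}
Let $y_v$ be the value of the literal $v\in S$ under the assignment. A group whose constraint is satisfied sees a word of $\calC+\psi$. Ignore the other groups, and ignore at most $N/d^2$ more so that equally many remain on each side.

Fix $c\in\F$. The set $X_S=\{v:y_v=c\}$ has exactly $\nu$ vertices on each side. By Lemma~\ref{lem:code}, we can form $X_T$ from exactly $Q-1$ vertices of score $\Gamma$ in each remaining group. Then $\tau^{X_S\cup X_T}$ is a bisection. By (F2), and since $|b_u|\le3d$,
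\[
\sum_{u\in X_T}b_u\ge\frac{Q-1}g\sum_{u\in T}b_u-N .
\]
As $c$ varies, the sets $X_S$ partition $S$. For some $c$, the majorities in $X_S$, computed in $G'$, therefore sum to at most $\frac1Q\sum_{v\in S}M_v(\tau)$. Both $X_S$ and $X_T$ have at most $\rho N$ vertices, and the edges inside each are the same in $G'$ as in $G$. Now~\eqref{eq:move} and Lemma~\ref{lem:gain} bound the change in the cut by $-\Xi/100+N+2\Xi/1000\le-\Xi/200$.
\end{proof}

\begin{proposition}\label{prop:complete}
Fix a stable good rule. There are a constant $\Delta$ and a randomized procedure with the following property. Given $(G,\sigma)$ from the model and an independent random instance of density $\Delta$, it a.a.s.\ produces a label $\omega$, a frame for its pair, and a rewiring $G'$. The law of $(G',\omega)$ is within $o(1)$ in total variation of the law of a graph from the model together with its label. If the rule is efficient, the procedure runs in polynomial time.
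\end{proposition}

\begin{proof}
Draw $\omega\sim\pi(\,\cdot\mid G)$, and compute $T$ and the groups as in Lemma~\ref{lem:frame}. If this does not give a frame, leave $G$ as it is; this has probability $o(1)$. Otherwise choose a uniformly random wiring. The probability of a given graph, label and wiring is
\[
\frac{\Pr(G)\,\pi(\omega\mid G)}{\#\{\text{wirings of the frame in }G\}} .
\]
The frame and the denominator are unchanged by installation.

Fix a group. Condition on $\omega$, on the frame, on the wirings of the other groups, and on all edges except the wired edges of this group. The possible wirings of the group correspond bijectively to the constraints whose installation is legal. The conditional probability of each is proportional to $\Pr(G_1)\pi(\omega\mid G_1)$, where $G_1$ is the resulting graph. Any two such graphs differ in boundedly many edges. Since $a,b>0$ and the rule is stable, any two of these weights are within a factor $B$ that does not depend on $n$.

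Let $G_0$ be the current graph. Read unused constraints of the instance one at a time. Reject the illegal ones, and accept a legal one with probability
\[
\frac1B\cdot\frac{\Pr(G_1)\,\pi(\omega\mid G_1)}{\Pr(G_0)\,\pi(\omega\mid G_0)}\in[B^{-2},1].
\]
Install the first constraint accepted. With an unlimited supply of constraints this is an exact sample from the conditional law, so it preserves the joint law of graph, label and wiring. Do this once for each group. A uniform constraint is legal with probability $1-o(1)$, so a.a.s.\ we read at most $2B^2N$ constraints in all. Since $N=O(\nu)$, a constant density suffices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
For (a), let $\calA$ be an accurate certifier, and take the rule of Proposition~\ref{prop:rules}(a). Given an instance on $\nu$ variables with the density $\Delta$ of Proposition~\ref{prop:complete}, put $n=\lceil\nu Q/\rho\rceil$ and sample $(G,\sigma)$. Run the procedure of that proposition. Accept if it produces a rewiring $G'$ and
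\begin{equation}\label{eq:accept}
\calA(G')\ge\cut(\tau)-\Xi/300 .
\end{equation}

Suppose that the instance is random. Then $(G',\omega)$ has, up to $o(1)$, the law of a graph from the model and its label. So with probability at least $3/4-o(1)$,
\[
\calA(G')\ge\bis(G')-n\ge\cut(\tau)-\Xi/400-n,
\]
and we accept. Now choose a constant $\zeta>0$ with $\zeta\lceil\Delta\nu\rceil\le N/d^2$, and suppose that the instance is $(1-\zeta)$-satisfiable. If $G$ is typical, Proposition~\ref{prop:sound} and $\calA(G')\le\bis(G')$ make~\eqref{eq:accept} impossible. So we accept with probability $o(1)$. We have built a $\zeta$-refuter for $\calC$, which is a Hadamard predicate because $Q=2$.

For (b), take the rule of Proposition~\ref{prop:rules}(b). Its $\rho$ can be fixed in advance, as its proof shows, and we apply it to the sequence $n=\lceil\nu Q/\rho\rceil$. The refuter samples $G$ with its own coins. The witness consists of a frame and a wiring in $G$, a rewiring $G'$ by the instance, and a string $w$. The refuter checks that these are valid and that~\eqref{eq:accept} holds for $\calA(G',w)$. For a random instance, Proposition~\ref{prop:complete} shows that a witness exists with probability at least $3/4-o(1)$ along the subsequence. Proposition~\ref{prop:sound} covers every frame and every rewiring. So for a $(1-\zeta)$-satisfiable instance, no witness exists when $G$ is typical.
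\end{proof}

\section{Estimates for small majorities}\label{sec:estimates}

It remains to prove Propositions~\ref{prop:soft} and~\ref{prop:rules}. We write $\phi$ and $\Phi$ for the standard normal density and distribution function.

\subsection{Every bisection has small majorities}

\begin{lemma}\label{lem:calc}
Let $h\ge0$, $\delta=0.85/(h+1.7)$ and $t\le0.85$. Put $\Psi(u)=\Phi(h+u)-\Phi(h-u)$. Then
\[
\Psi(t-\delta)-t^2/2\le-c\,\delta^2\phi(h).
\]
\end{lemma}

\begin{proof}
Let $u=t-\delta$. We have $\max_x(x+1.7)\phi(x)<0.776$ and $\max|\phi'|<0.242$. If $u\ge0$, then
\[
(h+1.7)\Psi(u)=\int_{-u}^u(h+x+1.7)\phi(h+x)\,dx-\int_{-u}^ux\big(\phi(h+x)-\phi(h)\big)dx\le2u\Big(0.776+\frac{0.242u^2}3\Big),
\]
which is at most $2u\cdot0.84$. Since $t^2/2\ge2u\delta$, this gives $\Psi(u)\le\frac{84}{85}\cdot\frac{t^2}2$, and $t\ge\delta$. If $-\delta/2\le u<0$, then $\Psi(u)\le0$ and $t\ge\delta/2$. If $u<-\delta/2$, then $\Psi(u)\le-\Psi(\delta/2)\le-c\,\delta\phi(h)$.
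\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:soft}]
By symmetry, we consider only bisections with $\langle\sigma,\tau\rangle\ge0$. Write $h=h(\tau)$, so that $h^2\le(1-\eps)\log d$. Let $S$ consist of the $\nu Q$ smallest majorities on each side. If the claimed bound fails, the largest majorities in $S_+$ and $S_-$ have average above $0.86\sqrt d/(h+1.7)$. Let $x\sqrt d$ be half their difference, so that $x$ has $O(n)$ possible values. Then
\begin{equation}\label{eq:gap}
M_v(\tau)/\sqrt d\ge\frac{0.86}{h+1.7}+x\tau_v\qquad\text{for all }v\notin S.
\end{equation}

\emph{Removing the communities.} Write $G=G_1\cup G_2$, where $G_1$ has all edge probabilities equal to $q$. The independent graph $G_2$ has edges only inside the communities, with probability $(p-q)/(1-q)$. A.a.s.\ they share at most $\log n$ edges. Let $A_1,A_2$ be their adjacency matrices. Then $(\E A_2\tau)_v=h\sqrt d\,\sigma_v+o(1)$.

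Fix $\tau$ and a vector $z\in\{0,\pm1\}^V$ with $\lceil\rho N\rceil$ nonzero entries. The variance of $z^TA_2\tau$ is at most $C\rho N\sqrt{d\log d}$. By Bernstein's inequality, it exceeds its mean by $\rho N\sqrt d/(2\log d)$ with probability at most $\exp(-c\rho N\sqrt d/\log^3d)\le7^{-N}$. So a.a.s., for every $\tau$, all but $\rho N$ entries of $A_2\tau$ are within $\sqrt d/\log d$ of $h\sqrt d\,\sigma_v$. Then~\eqref{eq:gap} implies that all but $3\rho N$ vertices satisfy
\begin{equation}\label{eq:gap1}
\tau_v(A_1\tau)_v/\sqrt d\ge\frac{0.86}{h+1.7}-\frac1{\log d}+x\tau_v-h\sigma_v\tau_v .
\end{equation}

\emph{Making the degrees independent.} Define $r$ by $r/n=q/(1-q)$. Replace $G_1$ by a multigraph with $\Poi(r/n)$ edges on each pair and $\Poi(r/2n)$ loops at each vertex. It is simple with probability bounded below, and conditioned on this it has the law of $G_1$. So it suffices to treat the multigraph.

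Fix $\tau$. Let $m_+$, $m_-$ and $m_0$ count the edges inside the two sides and across. Their means are $rn/2$, $rn/2$ and $rn$. Define $\alpha_\pm$, $\alpha_0$ and $t$ by
\[
2m_\pm=\frac{n\alpha_\pm^2}r,\qquad m_0=\frac{n\alpha_0^2}r,\qquad t\sqrt d=\frac{\alpha_++\alpha_-}2-\alpha_0 .
\]
As in the proof of (T3), a.a.s.\ every $\tau$ has all three counts in $G_1$ within $C\sqrt d\,N$ of their means, and has $\tau^TA_1\tau\le1.68\sqrt d\,N$. We restrict to such counts. Then $\alpha_\pm,\alpha_0=r+O(\sqrt d)$, and
\[
\tau^TA_1\tau=2(m_++m_--m_0)=2t\sqrt d\,N+O(N).
\]
In particular $t\le0.85$.

Let $f_v$ and $f'_v$ be the degrees of $v$ into its own side and into the other. Given the counts, the endpoints of the edges are independent and uniform on their sides. So the degrees have the law of independent variables $f_v\sim\Poi(\alpha_{\tau_v})$ and $f'_v\sim\Poi(\alpha_0)$, conditioned on their four sums. Write $\Pr'$ for the unconditioned product law, and $\Poi(m;\lambda)$ for the Poisson mass function. For any event $\calE$ concerning the degrees,
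\begin{align*}
\Pr(\calE,m_+,m_-,m_0)&\le{\Pr}'(\calE)\,\frac{\Poi(m_0;rn)}{\Poi(m_0;n\alpha_0)^2}\prod_\pm\frac{\Poi(m_\pm;rn/2)}{\Poi(2m_\pm;n\alpha_\pm)}\\
&\le{\Pr}'(\calE)\,n^{O(1)}\exp\Big(-\frac nr(\alpha_0-r)^2-\frac n{2r}\sum_\pm(\alpha_\pm-r)^2\Big)\\
&\le{\Pr}'(\calE)\exp\big(-Nt^2/2+o(N)\big).
\end{align*}
The second line is Stirling's formula. The third uses convexity and $2r\le d+o(1)$.

\emph{The first moment.} By the Koml\'os--Major--Tusn\'ady theorem~\cite{KMT}, for $\lambda\ge2$ one can couple $\Poi(\lambda)$ with a standard normal $Z$ so that $\Pr(|\Poi(\lambda)-\lambda-\sqrt\lambda Z|>C\log\lambda+y)\le Ce^{-cy}$. Also $\alpha_\pm+\alpha_0=d+O(\sqrt{d\log d})$. Under $\Pr'$, outside an event of probability $d^{-10}$, we may therefore write
\[
f_v-f'_v=\alpha_{\tau_v}-\alpha_0+\sqrt d\,Z+O(\log^2d).
\]
Let $\delta$ be as in Lemma~\ref{lem:calc}, and put $u=t-\delta$ and $x'=x-(\alpha_+-\alpha_-)/(2\sqrt d)$. The difference between $0.86$ and $0.85$ absorbs the error terms, so~\eqref{eq:gap1} has probability at most
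\[
\Phi(u+h\sigma_v\tau_v-x'\tau_v)+d^{-10}.
\]

Both $\sigma$ and $\tau$ are bisections, so the vertices can be matched in pairs with opposite values of both. Since $\Phi$ is log-concave, the product of the two bounds in a pair is at most $(\Phi(u+h\sigma_v\tau_v)+2d^{-5})^2$. Choosing the $3\rho N$ exceptional vertices and omitting their factors costs at most $\exp(C\rho N\log d)$.

Fix $h$, $x$ and the counts, and sum over $\tau$. For an upper bound we may sum over all sign vectors, which gives
\[
\big(\Phi(u+h)+\Phi(u-h)+4d^{-5}\big)^N\exp\big(-Nt^2/2+C\rho N\log d\big)\le\exp\Big(N\big(\Psi(u)-t^2/2+C\rho\log d\big)\Big).
\]
Now $\delta^2\phi(h)\ge cd^{-1/2+\eps/2}/\log d$, whereas $\rho\le d^{-1/2+\eps/4}$. By Lemma~\ref{lem:calc} the bound is exponentially small in $N$. There are only polynomially many choices of $h$, $x$ and the counts.
\end{proof}

\subsection{Stable rules}

\begin{proof}[Proof of Proposition~\ref{prop:rules}(b)]
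Fix any admissible $\rho\le d^{-1/2+\eps/4}$. The largest value of $\sum_vM_v(\tau)$ over bisections is $2|E(G)|-4\bis(G)$. By concentration, along a subsequence it is a.a.s.\ $(\beta_0+o(1))\sqrt d\,N$ for some constant $\beta_0$. Choose a rational $\beta_1\in(\beta_0,\beta_0+0.01)$ and let $\beta=\max\{1.7,\beta_1\}$. Then a.a.s.\ every bisection meets the first condition of softness. By~\eqref{eq:mean}, a minimum bisection has $h(\tau)+1.7\ge\beta$.

Let the label be a pair, drawn with probability proportional to $e^{-\mathcal H}$, where
\[
\mathcal H(\tau,S)=\cut(\tau)+\Big(\sum_{v\in S}M_v(\tau)-\frac{0.86}\beta\sqrt d\,|S|\Big)_+ .
\]
One edge changes $\mathcal H$ by at most three, so the rule is stable. By Proposition~\ref{prop:soft}, a.a.s.\ $\min\mathcal H=\bis(G)$. There are at most $4^N$ pairs, so the pair drawn a.a.s.\ has $\mathcal H\le\bis(G)+2N$. Its cut exceeds $\bis(G)$ by at most $2N$, and its penalty term is at most $2N$. Since $\Xi\ge d^{\eps/6}N$, the rule is good.
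\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rules}(a)]
Take $\beta=\sqrt s+1.7$ and an admissible $\rho$ between $\frac13e^{-(1+\eps/2)s/2}$ and $e^{-(1+\eps/2)s/2}$. This is possible because $s_0\le s\le(1-\eps)\log d$. Put
\[
\alpha=e^{-0.45s},\qquad\Upsilon=\alpha^{7/5}\sqrt d\,N .
\]
Since $\rho\ge e^{-0.55s}/3$, we have $\Upsilon\le C\beta e^{-0.08s}\,\Xi$. So $\Upsilon/\Xi$ is as small as we like when $s_0$ is large.

Mark $v$ \emph{red} if $M_v<0$, \emph{blue} if $0\le M_v\le\sqrt d/(20\beta)$, and \emph{white} otherwise. Independently for each vertex, with probability $2^{-\lceil d\rceil}$, replace the mark by a uniformly random one. The label is the list of marks. Let $X_0$ be the first, in a fixed order, among the largest sets of red vertices with equally many in each community. Put $\tau=\sigma^{X_0}$, and let $S$ consist of the first $\nu Q$ blue vertices in each community. An edge affects the laws of only two marks, so this rule is stable, and it is clearly efficient.

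By the Berry--Esseen theorem, a vertex is blue with probability at least $\phi(\sqrt s)/(20\beta)-C/\sqrt d\ge2\rho$. So $S$ exists a.a.s. The Chernoff bound with parameter $0.98\mu/d$, the bound $\E|M_v-\mu|\le\sqrt d+o(1)$, and concentration show that a.a.s.
\begin{equation}\label{eq:tails}
|X_0|\le e^{-0.47s}N,\qquad\sum_v(0.02\mu-M_v)_+\le e^{-0.47s}\sqrt d\,N,\qquad\sum_v|M_v-\mu|\le2\sqrt d\,N .
\end{equation}
The vertices with replaced marks, and the red vertices left out of $X_0$, a.a.s.\ have total degree at most $\Upsilon$.

If $X$ has $xN$ vertices, half in each community, then $\sigma_X^T\bar A\sigma_X=\mu x^2N$. By (T2),
\begin{equation}\label{eq:quad}
|\sigma_X^TA\sigma_X|\le\mu x^2N+C\max\{x,\alpha\}^{7/5}\sqrt d\,N,
\end{equation}
which is at most $C\Upsilon$ when $x\le\alpha$. Apply this to $S$, $X_0$ and $S\cup X_0$ to get $|\sigma_S^TA\sigma_{X_0}|\le C\Upsilon$. Hence
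\[
\sum_{v\in S}M_v(\tau)=\sum_{v\in S}M_v-2\sigma_S^TA\sigma_{X_0}\le\frac{\sqrt d\,|S|}{20\beta}+C\Upsilon\le\frac{\sqrt d\,|S|}{10\beta}.
\]
With~\eqref{eq:mean}, this shows that the pair is soft.

Let $b^*=\cut(\sigma)+\sum_v\min\{M_v,0\}$. By~\eqref{eq:flip} and~\eqref{eq:quad}, $\cut(\tau)\le b^*+C\Upsilon$. It remains to show that $\bis(G)\ge b^*-C\Upsilon$. Up to sign, every bisection is $\sigma^X$ for a set $X$ as above with $x\le1/2$. If $x\le\alpha$, then~\eqref{eq:flip} and~\eqref{eq:quad} give $\cut(\sigma^X)\ge b^*-C\Upsilon$. For larger $x$, they combine with~\eqref{eq:tails} to give
\[
\cut(\sigma^X)-\cut(\sigma)\ge
\begin{cases}
(0.02\mu-0.01\mu-C\sqrt d)\,xN&\text{if }\alpha<x\le0.01,\\
(\mu x-\mu x/2-C\sqrt d)\,N&\text{if }0.01<x\le1/2 .
\end{cases}
\]
Both bounds are positive when $s\ge s_0$, and $\cut(\sigma)\ge b^*$. Thus $\cut(\tau)\le\bis(G)+C\Upsilon\le\bis(G)+\Xi/400$.
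\end{proof}

\end{document}
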